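\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\erf}{erf}

\title{Ancient Ricci flows with uniformly positive isotropic curvature:\\ classification without noncollapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

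\begin{document}
\maketitle

\begin{abstract}
We classify the complete ancient solutions to the Ricci flow with uniformly PIC in every dimension $n\ge4$. Each of them is the Bryant soliton, or a quotient of a shrinking sphere, a shrinking cylinder or Perelman's ancient oval. Neither noncollapsing nor a curvature bound is assumed. We also prove that a complete $4$-dimensional ancient solution with weakly PIC has nonnegative curvature operator, which settles a conjecture of Cho and Li in dimension four.
\end{abstract}

\tableofcontents

\section{Introduction}

Singularities of the Ricci flow are modeled on ancient solutions. The models which come from a closed manifold are $\kappa$-noncollapsed by Perelman's work \cite{P}, and in dimension three all $\kappa$-noncollapsed ancient solutions are known \cite{B20,BDS}. The noncollapsing assumption cannot be removed there. The product of the cigar soliton with a line and the flying wings of Lai \cite{Lai} are collapsed ancient solutions with nonnegative curvature.

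In higher dimensions, a parallel theory has been developed for \emph{positive isotropic curvature} (PIC), beginning with Hamilton \cite{H97} for $n=4$ and Brendle \cite{B19} for $n\ge12$. Brendle and Naff \cite{BN} classified the noncompact $\kappa$-noncollapsed ancient solutions with uniformly PIC, weakly PIC$_2$ and bounded curvature. The compact case is due to Brendle, Daskalopoulos, Naff and \v Se\v sum \cite{BDNS}. Cho and Li \cite{CL} showed that, for $n=4$ and $n\ge12$, the last two hypotheses of Brendle and Naff are superfluous. The pinching cones needed in the other dimensions were then found by Z.~Chen \cite{ZC} for $n\ge9$, by Cho \cite{Cho} for $n=8$, and by Brendle and Tsiamis \cite{BT} for all $n\ge5$. The outcome is the following.

\begin{thm}[Theorem 1.2 of \cite{CL}, Corollary 1.2 of \cite{BT}]\label{thm:known}
For $n\ge4$, a complete, noncompact, $\kappa$-noncollapsed ancient solution with uniformly \emph{PIC} is a quotient of a shrinking round cylinder or the Bryant soliton.
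\end{thm}

All of these classifications assume noncollapsing. Our first main result removes this assumption, and covers compact and noncompact solutions together.

\begin{thm}\label{thm:main1}
Let $(M^n,g(t))_{t\in(-\infty,0]}$, $n\ge4$, be a complete ancient solution to the Ricci flow with uniformly \emph{PIC}. Then its universal cover is $\kappa$-noncollapsed for some $\kappa>0$. Up to scaling, diffeomorphism and translation in time, the universal cover is one of the following:
\begin{enumerate}[label=(\roman*)]
\item the shrinking round sphere $S^n$;
\item Perelman's ancient oval on $S^n$;
\item the shrinking round cylinder $S^{n-1}\times\R$;
\item the Bryant soliton.
\end{enumerate}
In particular, if $M$ is noncompact, then the solution is a quotient of a shrinking cylinder or the Bryant soliton.
\end{thm}

It follows that the Bryant soliton is the only complete steady gradient soliton with uniformly PIC. The word ``uniformly'' cannot be dropped, since Lai \cite{Lai} constructed other steady solitons with positive curvature operator in every dimension $n\ge4$. One must also pass to the universal cover to obtain noncollapsing, as $S^{n-1}\times S^1$ shows. Automatic noncollapsing was known for certain positively curved Type I solutions \cite{ChZ}. Related results for the mean curvature flow are in \cite{BLL}.

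The proof has three parts. First, we obtain the estimates $|\na^k\Rm|\le C_kR^{1+k/2}$, see Theorem \ref{thm:der}. Such estimates are usually derived from noncollapsing. We derive them from the positivity of the Einstein tensor, through a refined Kato inequality and a two-point maximum principle. Second, we take limits in exponential charts, where collapsing is invisible. This gives a neck theorem and a bound for the curvature at bounded distance, see Lemma \ref{lem:neck} and Proposition \ref{prop:bcbd}. Third, the volume of a neck is determined, up to a constant factor, by the fundamental group of its cross-section, and this group is constant along a chain of necks. Hence noncollapsing at one point spreads over the whole time slice. Such a point is supplied by the soul theorem or by the theorems of Klingenberg and Synge.

Our second main result concerns curvature improvement without uniformity. Cho and Li conjectured that a complete ancient solution with weakly PIC has weakly PIC$_2$ \cite[Conjecture 7.2]{CL}. We prove a stronger statement in dimension four.

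\begin{thm}\label{thm:main2}
Every complete $4$-dimensional ancient solution to the Ricci flow with weakly \emph{PIC} has nonnegative curvature operator.
\end{thm}

This was known for shrinking solitons \cite{LNW}, and for solutions which are uniformly PIC or K\"ahler \cite[Lemmas 4.4 and 4.6]{CL}. For general ancient solutions with weakly PIC in dimension four, Cao and Xie \cite{CX} proved that the Ricci curvature is $2$-nonnegative. We start from their inequality and deform it to the nonnegativity of the curvature operator. We do not prove the conjecture for $n\ge5$.

Section 2 collects the results that we quote. Theorem \ref{thm:main2} is proved in Section 3. Section 4 contains the derivative estimates, and Section 5 the study of necks. Theorem \ref{thm:main1} is proved in Section 6, and Section 7 records what remains open.

\section{Preliminaries}

Manifolds are connected, and ancient solutions are defined on $(-\infty,0]$. We write $R$ for the scalar curvature and $\Box=\partial_t-\Delta$. Tensors are differentiated in time using Uhlenbeck's trick, so that $\Box\Rm=Q(\Rm)$ with
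\[
Q(\Rm)_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.
\]
A \emph{segment} is a minimizing geodesic with unit speed.

\begin{defn}
\begin{enumerate}[label=(\roman*)]
\item The isotropic curvature of an orthonormal $4$-frame is
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}.
\]
A solution has \emph{weakly PIC} if this is always nonnegative. It has \emph{uniformly PIC} if $R>0$ and this is always at least $4\theta R$, for a constant $\theta>0$.
\item A curvature tensor has \emph{weakly (strictly) PIC$_2$} if $\Rm(\zeta,\bar\zeta)\ge0$ $(>0)$ for all nonzero decomposable $\zeta\in\bigwedge^2\C^n$. In dimension three this means nonnegative (positive) sectional curvature.
\item A solution is \emph{$\kappa$-noncollapsed} if $\Vol B_t(x,s)\ge\kappa s^n$ whenever $|\Rm|(\cdot,t)\le s^{-2}$ on $B_t(x,s)$.
\end{enumerate}
\end{defn}

For $n=4$, the definition of uniformly PIC in \cite{CL} is formally stronger than ours. By Theorem \ref{thm:main2}, the two agree for complete ancient solutions.

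The next lemma rests on the localization argument of B.-L.~Chen \cite{C}. It is \cite[Corollary 2.4]{CL} applied to $\min\{f,0\}$.

\begin{lem}\label{lem:chen}
Let $f$ be a continuous function on a complete ancient solution, and let $\delta>0$. If $\Box f\ge\delta f^2$ in the barrier sense at each point where $f<0$, then $f\ge0$.
\end{lem}

\begin{thm}[\cite{CL,BT}]\label{thm:pic2}
For $n\ge5$, a complete ancient solution with uniformly \emph{PIC} has weakly \emph{PIC}$_2$.
\end{thm}

For $n\ge12$ this is \cite[Theorem 3.2]{CL}. In general, \cite[Proposition 3.1]{CL} places the curvature in one of the cones of \cite[Theorem 1.3]{BT}. Then \cite[Theorem 3.3]{CL} gives weakly PIC$_1$, and \cite[Proposition 6.2]{LN} gives weakly PIC$_2$. None of these steps uses noncollapsing or bounded curvature.

\begin{thm}\label{thm:class}
Let $(M^n,g(t))$, $n\ge4$, be a simply connected, complete, $\kappa$-noncollapsed ancient solution with uniformly \emph{PIC} and weakly \emph{PIC}$_2$.
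\begin{enumerate}[label=(\alph*)]
\item If $M$ is noncompact, it is a shrinking cylinder or the Bryant soliton \emph{\cite{BN}, \cite[Theorem 5.7]{CL}}.
\item If $M$ is compact, it is a shrinking sphere or Perelman's ancient oval \emph{\cite{BDNS}}.
\end{enumerate}
\end{thm}

The bounded curvature required in \cite{BDNS} follows, for compact $M$, from the Harnack inequality \cite{B09}.

\begin{lem}[\cite{BW,BS1}]\label{lem:cones}
For each $m\ge3$ there is a continuous family $\cC(s)$, $s>0$, of closed convex $O(m)$-invariant cones of curvature tensors on $\R^m$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For $0\ne S\in\cC(s)$, the tensor $Q(S)$ lies in the interior of the tangent cone of $\cC(s)$ at $S$.
\item Every compact set of tensors with strictly \emph{PIC}$_2$ lies in some $\cC(s)$.
\item As $s\to\infty$, $\cC(s)$ converges to the ray of tensors with constant nonnegative curvature.
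\end{enumerate}
\end{lem}

We use the comparison theorems in \cite{CE} freely. We also use Gromov's theorem on almost flat manifolds \cite{Gr} in the following form. There is $\ep(m)>0$ such that a closed $m$-manifold with $|\sec|\diam^2\le\ep(m)$ has infinite fundamental group. Together with Myers' theorem, this gives
\begin{equation}\label{eq:gromov}
\Sigma^m\text{ closed},\quad m\ge2,\quad 0<\sec\le K\quad\Longrightarrow\quad\diam\Sigma\ge(\ep(m)/K)^{1/2}.
\end{equation}

\section{4-dimensional curvature improvement}

In this section we prove Theorem \ref{thm:main2}. We may assume that $M$ is oriented. With respect to $\bigwedge^2=\bigwedge_+\oplus\bigwedge_-$, write
\[
\Rm=\begin{pmatrix}A&B\\B^t&C\end{pmatrix},\qquad\tau=\tr A=\tr C.
\]
In Hamilton's normalization \cite{H86}, $\Box A,\Box B,\Box C,\Box\tau$ are equal to
\[
\dot A=A^2+BB^t+2A^\sharp,\quad\dot B=AB+BC+2B^\sharp,\quad\dot C=C^2+B^tB+2C^\sharp,\quad\dot\tau=\tau^2+|B|^2.
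\]
We regard the blocks also as bilinear forms. Given unit vectors $\varphi\in\bigwedge_+$ and $\psi\in\bigwedge_-$, let $A_0,B_0,C_0$ be their restrictions to $\varphi^\perp$ and $\psi^\perp$. Then
\[
A^\sharp(\varphi,\varphi)=\det A_0,\qquad C^\sharp(\psi,\psi)=\det C_0,\qquad|B^\sharp(\varphi,\psi)|=|\det B_0|.
\]
We denote the operator norm by $\|\cdot\|$ and the trace norm by $\|\cdot\|_1$. If $A\ge0$, we put $|u|_A=A(u,u)^{1/2}$.

\subsection{Two algebraic lemmas}

Splittings like the following one occur in the theory of operator spaces, see \cite{HM}.

\begin{lem}\label{lem:split}
Let $A,C\ge0$ and $\lambda,m>0$. Suppose that
\begin{equation}\label{eq:pinch}
B(u,v)\le\lambda|u|_A|v|_C+m|u||v|\qquad\text{for all }u,v.
\end{equation}
Then $B=\lambda B'+mU$, where $|B'(u,v)|\le|u|_A|v|_C$ for all $u,v$ and $\|U\|\le1$.
\end{lem}

\begin{proof}
By approximation we may assume $A,C>0$. The sums $\lambda B'+mU$ form a compact convex set with support function
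\[
X\mapsto\lambda\|A^{1/2}XC^{1/2}\|_1+m\|X\|_1.
\]
It suffices to bound $\langle B,X\rangle$ by this function for invertible $X$. Take polar decompositions
\[
X=P_1O_1,\qquad A^{1/2}XC^{1/2}=(A^{1/2}P_2A^{1/2})O_2,
\]
with $P_1,P_2>0$ and $O_1,O_2$ orthogonal. There is a basis $u_i$ with $P_1=\sum u_iu_i^t$ and $P_2=\sum k_iu_iu_i^t$, where $k_i>0$. Write $X=\sum u_iv_i^t$. Then $v_i=O_1^tu_i$ and $C^{1/2}v_i=k_iO_2^tA^{1/2}u_i$. Hence
\[
\sum|u_i||v_i|=\|X\|_1,\qquad\sum|u_i|_A|v_i|_C=\|A^{1/2}XC^{1/2}\|_1.
\]
Now apply \eqref{eq:pinch} to each term of $\langle B,X\rangle=\sum B(u_i,v_i)$.
\end{proof}

\begin{lem}\label{lem:alg}
There is an absolute constant $K$ with the following property. Let $0<\mu\le m\le1$ and $\lambda=1/(1+\mu)$, and let $A,C\ge0$ have trace $1$. Suppose that \eqref{eq:pinch} holds, with equality for unit vectors $\varphi,\psi$ such that $a=A(\varphi,\varphi)>0$ and $c=C(\psi,\psi)>0$. Then, with $k=\sqrt{c/a}$,
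\[
\Phi:=\frac\lambda2\Big(k\dot A(\varphi,\varphi)+k^{-1}\dot C(\psi,\psi)\Big)+\mu\dot\tau-\dot B(\varphi,\psi)\ge\mu^4-K(m-\mu).
\]
\end{lem}

\begin{proof}
Put $\sigma=\sqrt{ac}$ and write $B=\lambda B'+mU$ as in Lemma \ref{lem:split}. The block matrix formed by $A,B',C$ is nonnegative. So $A=P^tP$, $B'=P^tS$ and $C=S^tS$ for linear maps $P,S$ into $\R^6$. Equality in \eqref{eq:pinch} forces $U\psi=\varphi$, $U^t\varphi=\psi$, and $P\varphi=\sqrt a\,e$, $S\psi=\sqrt c\,e$ for a unit vector $e$. Define
\[
\xi=P^te=\sqrt a\,\varphi+\alpha,\qquad\eta=S^te=\sqrt c\,\psi+\gamma,
\]
where $\alpha\perp\varphi$ and $\gamma\perp\psi$. Then
\begin{equation}\label{eq:vec}
A\varphi=\sqrt a\,\xi,\quad C\psi=\sqrt c\,\eta,\quad B\psi=\lambda\sqrt c\,\xi+m\varphi,\quad B^t\varphi=\lambda\sqrt a\,\eta+m\psi.
\end{equation}
Set
\[
\omega=\frac{a+c}2,\qquad X=\frac{|\xi|^2+|\eta|^2}2,\qquad W=X-|\alpha||\gamma|.
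\]
We have $|\xi|,|\eta|\le1$, so $\sigma\le\omega\le W\le X\le1$.

Let $\sigma_1\le\sigma_2$ be the singular values of the restriction of $B'$ to $\varphi^\perp\times\psi^\perp$, and let $b_1\le b_2$ be those of $B_0$. Then
\begin{equation}\label{eq:sing}
b_j\le\lambda\sigma_j+m,\qquad\sigma_1\sigma_2\le\sqrt{\det A_0\det C_0},\qquad\sigma_1+\sigma_2\le1-W.
\end{equation}
For the last inequality, split $P$ and $S$ into their components along $e$ and orthogonal to $e$. The orthogonal components have squared Hilbert--Schmidt norms $1-|\xi|^2$ and $1-|\eta|^2$. Therefore
\[
\sigma_1+\sigma_2\le|\alpha||\gamma|+\sqrt{(1-|\xi|^2)(1-|\eta|^2)}\le|\alpha||\gamma|+1-X.
\]

Using \eqref{eq:vec}, \eqref{eq:sing}, $ka=c/k=\sigma$ and $k+k^{-1}=2\omega/\sigma$, we find
\begin{align*}
\frac\lambda2\Big(k\dot A(\varphi,\varphi)+k^{-1}\dot C(\psi,\psi)\Big)&\ge\lambda(1+\lambda^2)\sigma X+2\lambda^2m\omega+\lambda m^2\frac\omega\sigma+2\lambda\sigma_1\sigma_2,\\
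\dot B(\varphi,\psi)&\le2\lambda\sigma X+2m\omega+2b_1b_2,\\
\dot\tau&=1+m^2+2\lambda m\sigma+\lambda^2(\sigma^2+c|\alpha|^2+a|\gamma|^2)+b_1^2+b_2^2.
\end{align*}
Insert these into $\Phi$. Then replace $m$ by $\mu$ and $b_j$ by $\max\{b_j-(m-\mu),0\}$. This increases the resulting lower bound by at most $K(m-\mu)$. Indeed, all quantities other than $\omega/\sigma$ are bounded, and the coefficient of $\omega/\sigma$ decreases. After the replacement, $b_j\le\lambda\sigma_j+\mu$.

It remains to estimate
\[
H=2\lambda\sigma_1\sigma_2-2b_1b_2+\mu(b_1^2+b_2^2).
\]
If $b_2<\mu$, then $2b_1b_2-\mu(b_1^2+b_2^2)\le2(1-\mu)\mu^2$, so replacing both $b_j$ by $\mu$ does not increase $H$. We may thus assume $b_2\ge\mu$. This gives $(b_1-\mu)(b_2-\mu)\le\lambda^2\sigma_1\sigma_2$. We also have $1+\mu-b_1-b_2\ge\lambda(W-\mu^2)$ by \eqref{eq:sing}, and $\max\{W-\mu^2,0\}^2\ge W^2-2\mu^2$. Hence
\begin{align*}
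H&=2\lambda\sigma_1\sigma_2-2(1+\mu)(b_1-\mu)(b_2-\mu)+\mu(1+\mu-b_1-b_2)^2-\mu(1-\mu^2)\\
&\ge\mu\lambda^2(W^2-2\mu^2)-\mu(1-\mu^2).
\end{align*}
Since $1-\lambda^2=\mu(2+\mu)\lambda^2$ and $\lambda(2+\mu)=2-\lambda\mu$, we arrive at
\begin{align*}
\Phi+K(m-\mu)\ge{}&2\mu^3(1-\lambda^2)+\mu\lambda^2\Big[W^2+\sigma^2+c|\alpha|^2+a|\gamma|^2-2\sigma X\Big]\\
&+\mu^2\lambda^2\Big[\lambda\sigma X+\frac{2\sigma}\lambda-2(2+\mu)\omega+\frac\omega{\lambda\sigma}\Big].
\end{align*}
The first term is at least $\mu^4$. The first bracket equals $(W-\sigma)^2+(\sqrt c\,|\alpha|-\sqrt a\,|\gamma|)^2$. For the second bracket, note that $2(\omega-\sigma)\le(1-\sigma)^2$, because $(1-a)(1-c)\ge0$. As $X\ge\omega\ge\sigma$, this bracket is at least
\[
\frac{\omega(1-\lambda\sigma)^2}{\lambda\sigma}-\frac{2(\omega-\sigma)}\lambda\ge\frac{(1-\lambda\sigma)^2-(1-\sigma)^2}\lambda\ge0.\qedhere
\]
\end{proof}

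\subsection{Proof of Theorem \ref{thm:main2}}

By \cite[Lemma 4.1]{CL} we have $A,C\ge0$. By \cite[Theorem 1.1]{CX} the Ricci curvature is $2$-nonnegative, which means that $\|B\|\le\tau$. For $\mu\in(0,1]$ define
\[
f_\mu=\min_{|\varphi|=|\psi|=1}\Big(\frac{|\varphi|_A|\psi|_C}{1+\mu}+\mu\tau-B(\varphi,\psi)\Big).
\]
Then $f_1\ge0$.

\textbf{Claim.} If $f_\nu\ge0$ everywhere, $0<\mu<\nu\le1$ and $K(\nu-\mu)\le\mu^4/2$, then $f_\mu\ge0$ everywhere.

Consider a point where $f_\mu<0$. Since $f_\mu\ge f_\nu-(\nu-\mu)\tau$, we have $\tau>0$ and $m:=\mu-f_\mu/\tau\in(\mu,\nu]$. Let $\varphi,\psi$ attain the minimum. Extend them by radial parallel transport, and constantly in time.

We have $B(\varphi,\psi)>0$ at the point. If $A(\varphi,\varphi)$ vanished there, it would have a minimum there, while $\Box A(\varphi,\varphi)\ge|B^t\varphi|^2>0$. This is impossible. So $A(\varphi,\varphi)>0$, and likewise $C(\psi,\psi)>0$.

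Thus Lemma \ref{lem:alg} applies to $\Rm/\tau$. With the constants $\lambda,k$ of that lemma, the function
\[
F=\frac\lambda2\big(kA(\varphi,\varphi)+k^{-1}C(\psi,\psi)\big)+\mu\tau-B(\varphi,\psi)
\]
touches $f_\mu$ from above. At the point it satisfies $\Box F\ge\frac12\mu^4\tau^2\ge\frac12\mu^4f_\mu^2$. The Claim now follows from Lemma \ref{lem:chen}.

Any $\mu\in(0,1)$ is reached from $1$ by finitely many applications of the Claim. Letting $\mu\to0$, we obtain $|B(u,v)|\le|u|_A|v|_C$ for all $u,v$. Together with $A,C\ge0$, this says that $\Rm\ge0$. \qed

\section{Derivative estimates}

Fix $n\ge4$ and $\theta>0$. Let $\cA$ be the class of complete $n$-dimensional ancient solutions with uniformly PIC with constant $\theta$. By Theorems \ref{thm:main2} and \ref{thm:pic2}, they have weakly PIC$_2$. In particular $\sec\ge0$ and $|\Rm|\le C(n)R$. From now on we write
\[
r=R^{-1/2},\qquad E=\tfrac12Rg-\Ric.
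\]
Unless stated otherwise, $c$ and $C$ denote positive constants which depend only on $n$ and $\theta$.

\begin{lem}\label{lem:E}
Every solution in $\cA$ satisfies $E\ge cRg$.
\end{lem}

\begin{proof}
For an orthonormal basis with $e_n=e$, we have $E(e,e)=\sum_{i<j<n}R_{ijij}$. If $n\ge5$, add the isotropic curvatures of the frames $(e_1,e_2,e_3,\pm e_4)$. This gives $E(e,e)\ge4\theta R$.

Let $n=4$. Consider the compact set of tensors with $\Rm\ge0$, $R=1$ and isotropic curvature at least $4\theta$. If $E(e,e)=0$ for such a tensor, then $\bigwedge^2e^\perp$ lies in its kernel. The eigenvalues $0\le h_1\le h_2\le h_3$ of $(R_{i4j4})$ then satisfy $h_1+h_2\ge4\theta$. Hence
\[
\sum_{i<j\le3}Q(\Rm)_{ijij}=2(h_1h_2+h_1h_3+h_2h_3)\ge8\theta^2.
\]
By compactness, for small $\delta$ the inequality $E(e,e)\le\delta R$ implies $(\Box E)(e,e)\ge4\theta^2R^2$. Let $f$ be the least eigenvalue of $E-\delta Rg$. Where $f<0$ we have $|f|\le\delta R$, and so $\Box f\ge(4\theta^2-2\delta)R^2\ge f^2$ if $\delta$ is small. Apply Lemma \ref{lem:chen}.
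\end{proof}

The next theorem uses only this positivity of $E$.

\begin{thm}\label{thm:der}
Let $(M^n,g(t))$ be a complete ancient solution with $R>0$ and $E\ge\delta|\Rm|g$ for some $\delta>0$. There are constants $c,C,C_k$, depending only on $n$, $\delta$ and $k$, such that for all $(x,t)$, with $r=r(x,t)$,
\[
|\Rm|\le Cr^{-2}\quad\text{on }B_t(x,cr)\times[t-cr^2,t],\qquad|\na^k\Rm|(x,t)\le C_kr^{-2-k}.
\]
In particular $|\na r|+|\partial_tr^2|\le C$.
\end{thm}

\begin{proof}
In this proof the constants depend on $n$ and $\delta$. Taking the trace of the hypothesis gives $|\Rm|\le C_0R$.

\textbf{Step 1}: A refined Kato inequality. Such inequalities are classical for Einstein metrics \cite{BKN}. Write $\Rm=hT$ with $h=|\Rm|$, and let $E_T=E/h\ge\delta g$. By the Bianchi identity $\operatorname{div}E=0$, so $E_T(\na h)=-h\operatorname{div}E_T$. Since $E_T$ depends linearly on $T$, there is $\beta\in(0,\frac12]$ with $h^2|\na T|^2\ge\beta|\na h|^2$. Therefore
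\[
|\na\Rm|^2=|\na h|^2+h^2|\na T|^2\ge(1+\beta)|\na h|^2.
\]
From $\Box h^2\le-2|\na\Rm|^2+Ch^3$ we get $\Box h\le-\beta|\na h|^2/h+Ch^2$. Consequently
\[
\Box h^{1-\beta}\le Ch^{2-\beta}.
\]
Choose $a>0$ so that $h^{1-\beta}\ge2a$ wherever $R=1$, and set
\[
u=h^{1-\beta}-aR,\qquad v=(C_0R)^{1-\beta}.
\]
We have $R\ge ch$ and $\Box R=2|\Ric|^2\ge ch^2$. Hence there is $K=K(n,\delta)$ such that
\begin{equation}\label{eq:uv}
u\le K,\qquad\Box u\le K,\qquad u\le v,\qquad v>0,\qquad\Box v\ge0.
\end{equation}

\textbf{Step 2}: A two-point estimate. The method is that of \cite{AC}; compare also \cite{Bam}. Fix $t_0\le0$ and $s_0>0$, and put $s=t-t_0+s_0$. The function $w(d,s)=\erf(d/(4\sqrt s))$ is increasing in $d$ and solves $w_s=4w_{dd}$. We claim that for $0<s\le s_0$,
\begin{equation}\label{eq:two}
u(y,t)-v(x,t)\le Ks+Kw(d_t(x,y),s).
\end{equation}

Fix $p\in M$. By \cite[Lemma 8.3(a)]{P}, on this compact time interval $\Box d_t(p,\cdot)$ is bounded below outside a small ball about $p$. Flatten $d_t(p,\cdot)$ near $p$, and add $1$ and a large multiple of $s$. We obtain a proper function $\rho\ge1$ with $\Box\rho\ge1$ in the barrier sense. For $\ep>0$ let
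\[
Z=u(y,t)-v(x,t)-Ks-Kw(d_t(x,y),s)-\ep\rho(x,t)-\ep\rho(y,t).
\]
By \eqref{eq:uv}, $Z$ is negative on the diagonal, outside a compact set, and for $s$ near $0$. So if $Z$ is positive somewhere, it has a maximum at some $(x,y,t)$ with $x\ne y$ and $s>0$.

Let $\gamma$ be a segment from $x$ to $y$, with a parallel orthonormal frame $e_1,\dots,e_n=\gamma'$. Let $\mathcal L$ be the sum of the second derivatives along the geodesics of $M\times M$ with initial velocities $(e_i,e_i)$, $i<n$, and $(-e_n,e_n)$. On functions of $x$ alone or of $y$ alone, $\mathcal L$ is the Laplacian.

Replace $\rho$ by upper barriers. Replace $d_t$ by the length of the curve obtained by moving $\gamma$ along $e_i$, or by prolonging $\gamma$ at both ends. These changes preserve the maximum. The time derivative of the length is $-\int\Ric(\gamma',\gamma')$. For $i<n$ the first variations vanish, and the second variations also add up to $-\int\Ric(\gamma',\gamma')$. Therefore
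\[
(\partial_t-\mathcal L)w=w_s-4w_{dd}=0,
\]
and
\[
0\le(\partial_t-\mathcal L)Z\le\Box u-\Box v-K-2\ep<0.
\]
This contradiction shows that $Z\le0$. Letting $\ep\to0$ gives \eqref{eq:two}.

\textbf{Step 3}: Comparison in space. Rescale so that $R(y,t_0)=1$. Then $u(y,t_0)\ge a$. Take $s=s_0=a/(4K)$ in \eqref{eq:two}. We obtain $v(x,t_0)\ge a/2$ whenever $d_{t_0}(x,y)$ is less than a small constant. Thus there are $c_1>0$ and $C_1\ge1$ such that, on every time slice,
\[
d(x,y)\le c_1r(y)\quad\Longrightarrow\quad r(x)\le C_1r(y).
\]
Put $C_2=2C_1$ and $c_2=c_1/C_2$. No point $y\in B(x,c_2r(x))$ can have $r(y)=r(x)/C_2$, since this would give $r(x)\le r(x)/2$. By continuity,
\begin{equation}\label{eq:space}
C_2^{-1}r(x)\le r\le C_2r(x)\qquad\text{on }B(x,c_2r(x)).
\end{equation}

\textbf{Step 4}: Comparison in time. Suppose that $R(y,t')>4C_2^2R(y,t)$ for some $t'<t$. Let $t_1\in(t',t)$ be the last time with $R(y,t_1)=4C_2^2R(y,t)$, and rescale so that $R(y,t_1)=1$. By \eqref{eq:space}, the curvature is bounded by $C$ on $B_s(y,c_2)$ for $s\in[t_1,t]$. Also $R(\cdot,t_1)\ge C_2^{-2}$ on $B_{t_1}(y,c_2)$.

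Let $\phi=\chi(d_s(y,\cdot))$, where $\chi$ decreases from $1$ to $0$ on $[c_2/4,c_2/2]$ and is constant otherwise. By \cite[Lemma 8.3(a)]{P}, $\Box\phi<C_3$ in the barrier sense. As $\Box R\ge0$ and $R>0$, the maximum principle gives
\[
R\ge C_2^{-2}\big(\phi-C_3(s-t_1)\big).
\]
Evaluating at $(y,t)$ yields $t-t_1\ge3/(4C_3)$. Hence $R(y,t')\le4C_2^2R(y,t)$ whenever $0\le t-t'\le c\,r(y,t)^2$.

Together with \eqref{eq:space}, this proves the curvature bound. The derivative bounds follow from Shi's local estimates \cite{Shi}, which need no bound on the injectivity radius.
\end{proof}

\section{Local models and necks}

In this section a \emph{slice} is a time slice of a solution in $\cA$. Rescaled slices are slices.

\subsection{Local models}

Consider a solution in $\cA$ and a point with $R(x,t)=1$. Pull back $g(t+\cdot)$ by the exponential map of $g(t)$ at $x$. By Lemma \ref{lem:E} and Theorem \ref{thm:der}, there is $\rho_0=\rho_0(n,\theta)>0$ such that the result is a Ricci flow on $\{|v|<\rho_0\}\times[-\rho_0^2,0]$, with uniform bounds in every $C^k$ and with $R\ge\frac12$. We call it the \emph{chart} at $(x,t)$.

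Every sequence of charts has a smoothly convergent subsequence. We call the limit a \emph{local model}. This way of treating collapsed flows is standard, see for instance \cite{Lott}. A local model has weakly PIC$_2$ and uniformly PIC.

\begin{lem}\label{lem:model}
If the curvature of a local model at $(0,0)$ does not have strictly \emph{PIC}$_2$, then at time $0$ the model is locally isometric to the round cylinder with $R=1$.
\end{lem}

\begin{proof}
\textbf{Step 1}: We recall the argument of \cite[Proposition 6.6]{B19}, which is local. Consider a Ricci flow on a ball of dimension $m\ge3$ with $R>0$ and weakly PIC$_2$. If $m\ge4$, assume that the isotropic curvature is positive. Suppose that strictly PIC$_2$ fails at some point at the final time. We show that at each earlier interior time there is a parallel unit vector field.

Let $q\ge0$ be the minimum of $\Rm(\zeta,\bar\zeta)$ over decomposable unit $\zeta$. Since the PIC$_2$ cone is preserved by Hamilton's ODE, $\Box q\ge-Cq$ locally in the barrier sense. So $q\equiv0$ by the strong maximum principle. At interior times the set of minimizing $\zeta$ is invariant under parallel transport, see \cite{BS2} and \cite[Appendix]{W}. As $R>0$, the holonomy group is not $SO(m)$. For $m=3$ it therefore fixes a vector.

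For $m\ge4$ we go through Berger's list. The groups $G_2$ and $\mathrm{Spin}(7)$ force $R=0$. A K\"ahler or quaternionic K\"ahler structure gives a frame with zero isotropic curvature, and so does a local product with both factors of dimension at least two. An irreducible symmetric space with positive isotropic curvature is round \cite{B10}, and has holonomy $SO(m)$. Only a one-dimensional factor is left, as claimed.

\textbf{Step 2}: Apply Step 1 to the model. Positive isotropic curvature does not allow two flat directions, so the kernel of $\Ric$ is one-dimensional. It is spanned by a smooth parallel unit field $e$, up to and including time $0$. Differentiating $\Ric(e)=0$ in time shows that $\partial_te=0$. So the flow is locally the product of a line and an $(n-1)$-dimensional Ricci flow. By Step 1 again, the latter has strictly PIC$_2$ at the base point at time $0$.

\textbf{Step 3}: Let $\mathcal K$ be the set of curvature tensors $S$ of these $(n-1)$-dimensional factors at the base point at time $0$, for all models as in the lemma. It is a compact set of tensors with strictly PIC$_2$.

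At any other point of such a model, $\Rm/R$ is a limit of normalized curvature tensors of solutions in $\cA$, and it has a flat direction. Hence the normalized curvature of the factor belongs to $\mathcal K$ at \emph{every} point and time.

By Lemma \ref{lem:cones}, $\mathcal K\subset\cC(s)$ for some $s$. Suppose that the supremum $s^*$ of such $s$ is finite. Then $\mathcal K\subset\cC(s^*)$, and some $S\in\mathcal K$ lies on the boundary. Choose a nonzero linear functional $\ell\ge0$ on $\cC(s^*)$ with $\ell(S)=0$. On the corresponding factor, evaluate $\ell$ on the curvature in a radially parallel frame. This function has a minimum at the base point at time $0$. Hence $\ell(Q(S))\le0$, which contradicts Lemma \ref{lem:cones}(a).

So $s^*=\infty$, and $\mathcal K$ consists of the tensor with constant curvature. Schur's lemma completes the proof.
\end{proof}

\begin{cor}\label{cor:prop}
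Let $(M_i,g_i)$ be slices and $R(x_i)=1$. Suppose that $\Rm(x_i)$ tends to the boundary of the \emph{PIC}$_2$ cone. Then for each $A$, uniformly on $B(x_i,A)$, we have $R\to1$ and $\na\Rm\to0$, and $\Rm$ converges to the curvature tensor of the round cylinder up to $O(n)$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:model} this holds on $B(x_i,\rho_0/2)$. Apply the same statement at points of that ball, and repeat finitely many times.
\end{proof}

We will smooth distance functions by the convolution of Greene and Wu \cite{GW}. For a $1$-Lipschitz function $b$ put
\[
b^\ep(y)=\int_{T_yM}b(\exp_yv)\,\eta_\ep(|v|)\,dv,
\]
where $\eta_\ep(|v|)\,dv$ is a smooth probability measure supported in $|v|\le\ep$. Then $|b^\ep-b|\le\ep$. In a chart, for small $\ep$, this is an integral operator whose kernel is smooth and determined by the metric. Thus, if charts converge to a model and the lifts of $b_i$ converge uniformly to $b$, then the lifts of $b_i^\ep$ converge smoothly to $b^\ep$ on the ball of half the radius.

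\subsection{Necks}

Put $K_0=1/((n-1)(n-2))$ and $D=4n$.

\begin{defn}
A point $x$ of a slice is the center of an \emph{$L$-neck} if there are a closed connected manifold $(\Sigma^{n-1},h)$ with $0.9K_0\le\sec\le1.1K_0$ and an embedding $F:\Sigma\times(-L,L)\to M$ such that $x\in F(\Sigma\times\{0\})$ and
\[
\tfrac14(h+dz^2)\le F^*(R(x)g)\le4(h+dz^2).
\]
\end{defn}

No lower bound on the volume of $\Sigma$ is included. By \eqref{eq:gromov} and Myers' theorem, $c\le\diam\Sigma<D$. Writing $N_a=F(\Sigma\times(-a,a))$, we have
\begin{equation}\label{eq:incl}
B(x,ar(x)/2)\subset N_a\subset B(x,4ar(x))\qquad\text{for }D\le a\le L.
\end{equation}

\begin{lem}\label{lem:neck}
For every $L$ there is $H=H(L,n,\theta)$ such that the midpoint $x$ of any segment of length $2Hr(x)$ in a slice is the center of an $L$-neck.
\end{lem}

\begin{proof}
Suppose that $R(x_i)=1$, and that $x_i$ is the midpoint of a segment $\sigma_i$ from $p_i$ to $q_i$ of length $2H_i\to\infty$. We show that $x_i$ is the center of an $L$-neck for large $i$. The second variation formula gives
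\[
\int_{-H_i}^{H_i}(1-|s|/H_i)^2\,\Ric(\sigma_i',\sigma_i')\,ds\le2(n-1)/H_i.
\]
Since $\Ric\ge0$ and $\na\Ric$ is bounded near $x_i$, we get $\Ric(\sigma_i',\sigma_i')\to0$ at $x_i$. So Corollary \ref{cor:prop} applies.

Let $b_i=d(p_i,\cdot)-H_i$. By Toponogov's theorem,
\[
0\le d(p_i,y)+d(q_i,y)-2H_i\le d(x_i,y)^2/H_i.
\]
Take any local model based at points within bounded distance of $x_i$, and let $b$ be a limit of the lifts of $b_i$. Hessian comparison from $p_i$ shows that $b$ is concave along geodesics, and from $q_i$ that it is convex. So $\na^2b=0$ and $b^\ep=b$. As $b$ is a limit of distance functions, $|\na b|=1$.

Hence, for a fixed small $\ep$, the functions $f_i=b_i^\ep$ satisfy
\[
|\na f_i|\to1,\qquad\na^2f_i\to0,\qquad\Ric(\na f_i,\na f_i)\to0
\]
uniformly at bounded distance from $x_i$. By the Gauss equation, the sectional curvatures of the level set of $f_i$ through $x_i$ converge to $K_0$ at bounded distance. By the proof of Myers' theorem, its component $\Sigma_i$ through $x_i$ is closed and has diameter less than $D$. The flow of $\na f_i/|\na f_i|^2$ embeds $\Sigma_i\times(-L,L)$, and the induced metric is close to the product metric.
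\end{proof}

Define the volume ratio at the curvature scale by
\[
V(x)=r(x)^{-n}\Vol B(x,r(x)).
\]

\begin{lem}\label{lem:k}
Let $L_0=8000D$. On the set of centers of $L_0$-necks in a slice, the number $k(x)=|\pi_1(\Sigma)|$ is well defined and locally constant. Moreover $c\le k(x)V(x)\le C$.
\end{lem}

\begin{proof}
Take $L_0$-necks $N,N'$ centered at $x,x'$, where $\frac12\le r(x)/r(x')\le2$ and $d(x,x')\le\min\{r(x),r(x')\}$. We allow $x=x'$. By \eqref{eq:incl},
\[
N_D\subset N'_{20D}\subset N_{400D}\subset N'_{8000D}.
\]
The composition of any two consecutive inclusions is a homotopy equivalence. So the middle inclusion induces an isomorphism of fundamental groups. This proves the first assertion.

The universal cover of $\Sigma$ is strictly $\frac14$-pinched. By Klingenberg's estimate and Bishop's inequality, its volume lies between two positive dimensional constants. Thus $\Vol N_D$ is comparable to $r(x)^n/k(x)$. Now use \eqref{eq:incl} and the Bishop--Gromov inequality.
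\end{proof}

\subsection{Bounded curvature at bounded distance}

The next proof follows Perelman's cone argument \cite[Section 12.1]{P}. The new difficulty is that the cone may be collapsed, even to a ray.

\begin{prop}\label{prop:bcbd}
For each $A$ there is $C(A)$, depending also on $n$ and $\theta$, such that on every slice $d(x,y)\le Ar(x)$ implies
\[
C(A)^{-1}\le\frac{r(y)}{r(x)}\le C(A),\qquad C(A)^{-1}\le\frac{V(y)}{V(x)}\le C(A).
\]
\end{prop}

\begin{proof}
The upper bound for $r(y)$ holds since $|\na r|\le C$. The bounds for $V$ follow from those for $r$ by the Bishop--Gromov inequality.

Suppose that the lower bound for $r(y)$ fails. Then there are slices $(M_i,g_i)$ with $r(x_i)=1$ and $\inf_{B(x_i,A+1)}r\to0$. After passing to a subsequence, $(M_i,x_i)$ converges to a nonnegatively curved Alexandrov space $(X,x)$, and $r$ converges to a Lipschitz function $r_\infty$. Let $y$ be a zero of $r_\infty$ nearest to $x$, and choose $y_i\to y$. Segments $\sigma_i$ from $y_i$ to $x_i$ subconverge to a segment $\sigma$, and $r_\infty(\sigma(s))>0$ for $s>0$.

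\textbf{Step 1}: We show that $\liminf_{s\to0}r_\infty(\sigma(s))/s>0$.

Otherwise there are $s_j\to0$ such that $r_j:=r_\infty(\sigma(s_j))$ satisfies $r_j/s_j\to0$. By Lemma \ref{lem:neck}, there are $L_j\to\infty$ with $L_jr_j\to0$ such that, for each large $j$, the point $\sigma_i(s_j)$ is the center of an $L_j$-neck when $i$ is large.

First fix one large $j$ and let $i\to\infty$. The cross-sections have diameter at least $c$, and $r_j>0$. So the central parts of the necks converge to a subset of $X$ containing a bi-Lipschitz copy of a square. A continuous function on a square has an infinite level set. Hence there are distinct points $z^1,z^2,z^3\in X$ at the same positive distance from $y$.

Now take any large $j$, then $i$ large, and join $\sigma_i(s_j)$ by segments to points approximating $z^1,z^2,z^3$. Two of these segments cross the same cross-section $F(\Sigma\times\{\pm L_j/2\})$. The crossing points subtend a comparison angle at most $C/L_j$ at $\sigma_i(s_j)$. By the monotonicity of comparison angles, so do the two endpoints. Letting $i\to\infty$ and then $j\to\infty$, we conclude that two of the $z^k$ coincide. This is a contradiction.

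\textbf{Step 2}: We pass to the tangent cone $(Y,o)$ of $X$ at $y$, which is a metric cone \cite{BGP}.

After rescaling along a diagonal sequence, and keeping the notation, we may assume that $(M_i,y_i)\to(Y,o)$ and $r(y_i)\to0$. The segments $\sigma_i$ have lengths tending to infinity and converge to a ray $\sigma$. Denote their far endpoints by $q_i$, and put $p_i=\sigma_i(1)$. By Step 1, we may assume that $r(p_i)$ converges to a positive number. In the rest of the proof, constants may depend on the sequence.

Since $r(y_i)\to0$, Corollary \ref{cor:prop} shows that the curvature at $p_i$ stays away from the boundary of the PIC$_2$ cone. So there are $\rho\in(0,\frac14)$ and $c>0$ such that
\begin{equation}\label{eq:pos}
c\le\sec\le C\qquad\text{on }B(p_i,\rho).
\end{equation}
We take $\rho$ smaller than the radius of the charts at $p_i$. There are two cases.

\textbf{Case 1.} The ball $B(\sigma(1),\rho/4)\subset Y$ contains a point $z$ which is not on $\sigma$.

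Choose $z_i\to z$. Segments $\gamma_i$ from $p_i$ to $z_i$ subconverge to a segment $\gamma$, which is not radial. As $Y$ is a cone, the function $h=\frac12d(o,\gamma)^2$ satisfies $h''=1$ and $(h')^2<2h$.

Let $h_i=\frac12d(y_i,\gamma_i)^2$. Take a segment of length $d$ from a point of $\gamma_i$ to $y_i$. Apply the second variation of energy to the field $(1-s/d)w$, where $w$ is the parallel extension of $\gamma_i'$. The curvature is nonnegative along this segment, and at least $c$ on an initial piece of length $\rho/2$. We obtain
\[
h_i''\le1-c'\Big(1-\frac{(h_i')^2}{2h_i}\Big)
\]
in the barrier sense, with $c'>0$ independent of $i$. This inequality passes to the uniform limit $h$ in the viscosity sense. So $h''<1$, a contradiction.

\textbf{Case 2.} The ball $B(\sigma(1),\rho/4)$ is contained in $\sigma$.

Replace $\rho$ by $\rho/8$. Then all points of $B(p_i,\rho)$ are within $o(1)$ of $\sigma_i$. On this ball,
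\[
b_i:=d(y_i,\cdot)=d(y_i,q_i)-d(q_i,\cdot)+o(1).
\]
In the charts at $p_i$, the lifts of $b_i$ subconverge to a function $b$. Hessian comparison from $q_i$ and from $y_i$ gives $0\le\na^2b\le2g$ along geodesics. Thus $b$ is $C^{1,1}$, and $|\na b|=1$.

We differentiate $b^\ep$ under the integral sign, in a smooth orthonormal frame. For $|v|\le\ep$, the map $y\mapsto\exp_yv$ is within $C\ep$ of the identity in $C^2$. So, for small $\ep$ and then large $i$, the function $f_i=b_i^\ep$ satisfies
\[
\tfrac12\le|\na f_i|\le2,\qquad-C\ep\,g_i\le\na^2f_i\le Cg_i\qquad\text{on }B(p_i,\rho/2),
\]
with $C$ independent of $\ep$.

Let $\Sigma_i$ be the level set of $f_i$ through $p_i$ in this ball. Since $|f_i-b_i|\le\ep$, it is contained in $B(p_i,3\ep)$ for large $i$. Hence it is a closed hypersurface. Any two of its points are joined in $M_i$ by a segment of length at most $6\ep$. Projecting this segment to $\Sigma_i$ along the flow of $\na f_i/|\na f_i|^2$ shows that $\Sigma_i$ is connected, with intrinsic diameter at most $C\ep$. By \eqref{eq:pos} and the Gauss equation, the sectional curvatures of $\Sigma_i$ lie in $[c-C\ep,C]$. For small $\ep$ this contradicts \eqref{eq:gromov}.
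\end{proof}

\section{Proof of Theorem \ref{thm:main1}}

We first show that $V$ is constant on each slice up to a bounded factor.

\begin{prop}\label{prop:V}
On every slice, $V(x)\le CV(y)$ for all $x,y$. If the slice contains no $L_0$-neck, then $\diam M\le Cr(x)$ for all $x$.
\end{prop}

\begin{proof}
Let $H=H(L_0,n,\theta)$ be given by Lemma \ref{lem:neck}. By Proposition \ref{prop:bcbd}, there is $H'$ such that $d(w,z)\le Hr(w)$ implies $d(w,z)<H'r(z)$.

Let $\sigma$ be a segment of length $\ell$ from $x$ to $y$. If $\ell\le H'(r(x)+r(y))$, apply Proposition \ref{prop:bcbd} at the endpoint where $r$ is larger. It shows that $V(x)$ and $V(y)$ are comparable, and that $\ell\le Cr(x)$.

Otherwise, consider the interval $I=[H'r(x),\ell-H'r(y)]$. Each point $w\in\sigma(I)$ has distance more than $Hr(w)$ from both $x$ and $y$. So it is the center of an $L_0$-neck. By Lemma \ref{lem:k}, $k$ is constant on $\sigma(I)$, and the values of $V$ at the two ends of $\sigma(I)$ are comparable. By Proposition \ref{prop:bcbd}, they are comparable to $V(x)$ and $V(y)$ respectively.
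\end{proof}

\begin{thm}\label{thm:nc}
Every simply connected solution in $\cA$ is $\kappa$-noncollapsed for some $\kappa>0$.
\end{thm}

\begin{proof}
If $|\Rm|\le s^{-2}$ on $B_t(x,s)$, then $s\le Cr(x,t)$. By the Bishop--Gromov inequality, it suffices to bound $V$ from below on $M\times(-\infty,0]$. By Proposition \ref{prop:V}, it suffices to do so at one point of each slice.

Suppose that a slice does not have strictly PIC$_2$. Apply Corollary \ref{cor:prop} to a constant sequence. The slice is then locally, and hence globally, a round cylinder, and $V$ is a dimensional constant. So we need only consider slices with strictly PIC$_2$. These have positive sectional curvature.

\textbf{Case 1.} $M$ is noncompact.

The soul of the slice is a point $p$. It is totally convex, so there is no geodesic loop at $p$. The injectivity radius at $p$ therefore equals the conjugate radius, which is at least $cr(p)$ by Theorem \ref{thm:der}. Hence $V(p)\ge c$.

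\textbf{Case 2.} $M$ is compact and $n$ is even.

By Klingenberg's theorem, the injectivity radius is at least $\pi/\sqrt{\max\sec}$. Hence $V\ge c$ at a maximum point of $R$.

\textbf{Case 3.} $M$ is compact and $n$ is odd.

If a slice contains an $L_0$-neck, its cross-section has even dimension and positive curvature. Synge's theorem gives $k\le2$, and Lemma \ref{lem:k} gives $V\ge c$ at the center. On a compact time interval, $V$ is bounded below by continuity. So it remains to treat the case where there are times $t_i\to-\infty$ without $L_0$-necks. We show that the solution is then round.

We claim that the tensors $\Rm/R$ on $M\times\{t_i\}$ stay away from the boundary of the PIC$_2$ cone. If not, pass to a subsequence and rescale at the offending points. The diameters are bounded by Proposition \ref{prop:V}. So the conclusion of Corollary \ref{cor:prop} holds on all of $M$.

In particular, the least eigenvalue of $\Ric$ is simple and uniformly separated from the others. As $M$ is simply connected, its eigenline is spanned by a global unit $1$-form $\eta_i$, and $\sup|\na\eta_i|\to0$.

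The first positive eigenvalue of the Laplacian on functions is at least $c$, because $\Ric\ge0$ and the diameter is bounded \cite{ZY}. The Hodge Laplacian on $2$-forms is also at least $c$. Indeed, the Weitzenb\"ock term on $2$-forms of the cylinder has the eigenvalues $2(n-3)K_0$ and $(n-2)K_0$, which are positive. Since $b_1(M)=0$, the Hodge decomposition gives
\[
\int|\eta_i|^2\le C\int\big(|d\eta_i|^2+|d^*\eta_i|^2\big)=o(1)\int|\eta_i|^2.
\]
This contradiction proves the claim.

By Lemma \ref{lem:cones}, the curvature at all times $t_i$ lies in one cone $\cC(s)$. By Hamilton's maximum principle \cite{H86}, it lies in $\cC(s)$ at all times. By \cite[Theorem 9]{BHS}, or \cite[Theorem 3.3]{CL}, it then lies in $\cC(s')$ for every $s'>s$. So the solution is a shrinking round sphere, and $V$ is constant.
\end{proof}

\emph{Proof of Theorem \ref{thm:main1}}: The universal cover belongs to $\cA$ for some $\theta$. It has weakly PIC$_2$ by Theorems \ref{thm:main2} and \ref{thm:pic2}, and it is $\kappa$-noncollapsed by Theorem \ref{thm:nc}. Theorem \ref{thm:class} gives the list (i)--(iv).

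If $M$ is noncompact, only (iii) and (iv) can occur. Every isometry of the Bryant soliton fixes its tip, so the Bryant soliton has no nontrivial smooth quotient. \qed

\section{Further discussion}

Theorem \ref{thm:main1} leaves no hypothesis beyond completeness and uniformly PIC. Without uniformity, the following part of the conjecture of Cho and Li remains open.

\begin{conj}[\cite{CL}]
For $n\ge5$, every complete ancient solution with weakly \emph{PIC} has weakly \emph{PIC}$_2$.
\end{conj}

The proof of Theorem \ref{thm:main2} uses the nonnegativity of the curvature operator on the two linear subspaces $\bigwedge_\pm$, which contain all isotropic planes. We do not know a substitute for this in higher dimensions.

\begin{thebibliography}{BDNS}\small
\bibitem[AC]{AC} B. Andrews, J. Clutterbuck, \emph{Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue}, Anal. PDE 6 (2013).
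\bibitem[Bam]{Bam} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem[BKN]{BKN} S. Bando, A. Kasue, H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
\bibitem[BW]{BW} C. B\"ohm, B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).
\bibitem[BLL]{BLL} T. Bourni, M. Langford, S. Lynch, \emph{Collapsing and noncollapsing in convex ancient mean curvature flow}, J. Reine Angew. Math. 801 (2023).
\bibitem[B09]{B09} S. Brendle, \emph{A generalization of Hamilton's differential Harnack inequality for the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem[B10]{B10} S. Brendle, \emph{Einstein manifolds with nonnegative isotropic curvature are locally symmetric}, Duke Math. J. 151 (2010).
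\bibitem[B19]{B19} S. Brendle, \emph{Ricci flow with surgery on manifolds with positive isotropic curvature}, Ann. of Math. 190 (2019).
\bibitem[B20]{B20} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. 225 (2020).
\bibitem[BDNS]{BDNS} S. Brendle, P. Daskalopoulos, K. Naff, N. \v Se\v sum, \emph{Uniqueness of compact ancient solutions to the higher dimensional Ricci flow}, J. Reine Angew. Math. 795 (2023).
\bibitem[BDS]{BDS} S. Brendle, P. Daskalopoulos, N. \v Se\v sum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).
\bibitem[BHS]{BHS} S. Brendle, G. Huisken, C. Sinestrari, \emph{Ancient solutions to the Ricci flow with pinched curvature}, Duke Math. J. 158 (2011).
\bibitem[BN]{BN} S. Brendle, K. Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. 27 (2023).
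\bibitem[BS1]{BS1} S. Brendle, R. Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. 22 (2009).
\bibitem[BS2]{BS2} S. Brendle, R. Schoen, \emph{Classification of manifolds with weakly $1/4$-pinched curvatures}, Acta Math. 200 (2008).
\bibitem[BT]{BT} S. Brendle, R. Tsiamis, \emph{Ricci flow on manifolds with positive isotropic curvature in all dimensions}, arXiv:2610.02325.
\bibitem[BGP]{BGP} Yu. Burago, M. Gromov, G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).
\bibitem[CX]{CX} H.-D. Cao, J. Xie, \emph{Four-dimensional gradient Ricci solitons with (half) nonnegative isotropic curvature}, arXiv:2403.19627.
\bibitem[CE]{CE} J. Cheeger, D. Ebin, \emph{Comparison theorems in Riemannian geometry}, North-Holland, 1975.
\bibitem[C]{C} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).
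\bibitem[ZC]{ZC} Z. Chen, \emph{Manifolds with positive isotropic curvature of dimension at least nine}, arXiv:2410.21078.
\bibitem[ChZ]{ChZ} L. Cheng, Y. Zhang, \emph{On the noncollapsedness of positively curved Type I ancient Ricci flows}, arXiv:2102.03508.
\bibitem[Cho]{Cho} J. H. Cho, \emph{Pinching cones for positive isotropic curvature in dimensions seven and eight}, arXiv:2608.26598.
\bibitem[CL]{CL} J. H. Cho, Y. Li, \emph{Ancient solutions to the Ricci flow with isotropic curvature conditions}, Math. Ann. 387 (2023). Numbering as in arXiv:2005.11866.
\bibitem[GW]{GW} R. Greene, H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem[Gr]{Gr} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).
\bibitem[HM]{HM} U. Haagerup, M. Musat, \emph{The Effros--Ruan conjecture for bilinear forms on $C^*$-algebras}, Invent. Math. 174 (2008).
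\bibitem[H86]{H86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).
\bibitem[H97]{H97} R. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. 5 (1997).
\bibitem[Lai]{Lai} Y. Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. 126 (2024).
\bibitem[LN]{LN} X. Li, L. Ni, \emph{K\"ahler-Ricci shrinkers and ancient solutions with nonnegative orthogonal bisectional curvature}, J. Math. Pures Appl. 138 (2020).
\bibitem[LNW]{LNW} X. Li, L. Ni, K. Wang, \emph{Four-dimensional gradient shrinking solitons with positive isotropic curvature}, Int. Math. Res. Not. (2018).
\bibitem[Lo]{Lott} J. Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. 339 (2007).
\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
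\bibitem[Shi]{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem[W]{W} B. Wilking, \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math. 679 (2013).
\bibitem[ZY]{ZY} J.-Q. Zhong, H.-C. Yang, \emph{On the estimate of the first eigenvalue of a compact Riemannian manifold}, Sci. Sinica Ser. A 27 (1984).
\end{thebibliography}

\end{document}
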